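\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\cross}{cr}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\einfty}{E_{\infty}}
\newcommand{\linf}{\Omega^{\infty}}
\newcommand{\sinf}{\Sigma^{\infty}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Lf}{L_{n}^{f}}
\newcommand{\spaces}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\tors}{\mathrm{tors}}

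\begin{document}

\title[Orientations of bounded arity]{Units of ring spectra and orientations of bounded arity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ando, Blumberg, Gepner, Hopkins, and Rezk showed that the Thom spectrum
$Mf$ of a map $f\colon b\to bgl_{1}A$ has an $\einfty$ $A$-algebra map to
$R$ exactly when $b\to bgl_{1}R$ is null.  A null homotopy involves
coherences of every arity.  We show that at finite chromatic height a
bounded arity is enough.  Suppose that $R$ is $\Lf$-local at the prime
$p$, for example $E(n)$-, $K(n)$-, or $T(n)$-local, and that $b$ is
$c$-connective with $pc\geq n+2$.  Then $Mf$ has an $\einfty$ map to $R$
if and only if it has a map commuting coherently with the operations of
arity at most $p^{n}$.  If $R$ is $p$-complete and $c\geq n+3$, then arity
$p^{n-1}$ is enough.  Both bounds are optimal, at every prime and every
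positive height.  For an arbitrary connective $b$, arity $(n+3)p^{n}$ is
enough, and arity $p^{n}$ can fail.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The $\einfty$ string orientation of $tmf$ \cite{AHR} is built using the
obstruction theory of Ando, Blumberg, Gepner, Hopkins, and Rezk
\cite{ABGHR}.  Let $A\to R$ be a map of $\einfty$ ring spectra, let $b$ be
a connective spectrum, and let $Mf$ be the Thom spectrum of
$f\colon b\to bgl_{1}A$.  Their theorem identifies $\einfty$ $A$-algebra
maps $Mf\to R$ with null homotopies of the map of spectra
\begin{equation}\label{eq:obs}
   b\longrightarrow bgl_{1}A\longrightarrow bgl_{1}R .
\end{equation}
An ordinary orientation only requires a null homotopy of the underlying
map of spaces.  Between these two conditions there is an infinite sequence
of others, indexed by the arity of the operations which the orientation is
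required to respect.

The purpose of this paper is to show that, when $R$ has finite chromatic
height, a finite stage of this sequence already forces \eqref{eq:obs} to
be null.  We also find the first stage at which this happens, provided
that $b$ is sufficiently connected.

\subsection{The discrete case}

Let $R$ be a commutative ring, and let
\[
   1\to R^{\times}\to P\to X\to 0
\]
be an extension of abelian groups.  The algebraic analogue of the Thom
spectrum is the $R$-algebra $\Z[P]\otimes_{\Z[R^{\times}]}R$.  Its
orientations are the set-theoretic sections of $P\to X$, and its algebra
maps to $R$ are the sections which are homomorphisms.  Whether a section
is a homomorphism can be tested on pairs of elements, so nothing happens
beyond arity two.

There is a similar bound whenever $R$ has no homotopy above some degree,
but it grows with that degree (compare \cite{Barkan}).  It says nothing
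about $K$-theory or elliptic cohomology.  For such rings we shall see that
the chromatic height takes over the role of the top degree.

\subsection{Orientations of bounded arity}

We work in $\infty$-categories.  Let $\Gamma$ be the category of finite
pointed sets, and let $\Gamma_{m}$ be the full subcategory of those with
at most $m$ elements besides the base point; $\Gamma_{\infty}=\Gamma$.  An
$\einfty$ algebra in a symmetric monoidal category $\mathcal{C}$ is a
section of $\mathcal{C}^{\otimes}\to\Gamma$ which preserves inert maps.

\begin{Definition}
If $M$ and $R$ are $\einfty$ algebras in $\mathcal{C}$, the space
$\Map_{\leq m}(M,R)$ of \emph{$m$-ary maps} is the space of maps between
the restrictions of these sections to $\Gamma_{m}$.
\end{Definition}

We use this for $A$-modules and for spaces.  The space of $0$-ary maps is
contractible, a $1$-ary map is a unital map, and an $\infty$-ary map is an
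$\einfty$ map.  In general an $m$-ary map is a map $M\to R$ which commutes
with the products $(M^{\otimes l})_{h\Sigma_{l}}\to M$ for $l\leq m$,
together with those coherences which involve at most $m$ inputs.

Fix a prime $p$.  Let $T(i)$ be the telescope of a $v_{i}$ self map of a
$p$-local finite spectrum of type $i$, with $T(0)=H\Q$, and let $\Lf$ be
localization at $T(0)\vee\dots\vee T(n)$.  A spectrum is
\emph{$c$-connective} if it has no homotopy below degree $c$, and
\emph{$t$-truncated} if it has none above degree $t$.

\begin{Definition}
An $\einfty$ ring spectrum $R$ is \emph{almost $\Lf$-local} if it is
$p$-local and the fiber of $R\to\Lf R$ is $n$-truncated.
\end{Definition}

Every $E(n)$-, $K(n)$-, or $T(n)$-local $\einfty$ ring spectrum is an
example, and so is its connective cover.  We allow $f$ to take values in
the Picard spectrum $\pic A$, whose $1$-connective cover is $bgl_{1}A$.

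\begin{Theorem}\label{t-main}
Let $A\to R$ be a map of $\einfty$ ring spectra with $R$ almost
$\Lf$-local.  Let $f\colon b\to\pic A$ be a map of spectra, where $b$ is
$c$-connective and $c\geq0$.
\begin{enumerate}
\item Suppose that $pc\geq n+2$, and let $m=p^{n}$.  Then there is an
$\einfty$ $A$-algebra map $Mf\to R$ if and only if there is an $m$-ary
map $Mf\to R$.
\item For any $c$, choose $k\geq0$ with $(k+2)(c+1)\geq n+4$, and let
$m=(k+1)p^{n}$.  Then every $m$-ary map $Mf\to R$ is homotopic, as a
$k$-ary map, to an $\einfty$ map.
\end{enumerate}
In both cases $\Map_{\leq\infty}(Mf,R)\to\Map_{\leq m}(Mf,R)$ is injective
on components and on homotopy groups.
\end{Theorem}

Part (1) covers every connected $b$ when $p\geq n+2$.  Part (2) with
$k=n+2$ shows that arity $(n+3)p^{n}$ is enough for every connective $b$.
The bounds improve for complete rings.

\begin{Theorem}\label{t-complete}
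In the situation of Theorem~\ref{t-main}, suppose that $R$ is $p$-complete
and $n\geq1$.
\begin{enumerate}
\item If $c\geq n+3$, then there is an $\einfty$ map $Mf\to R$ if and only
if there is a $p^{n-1}$-ary map.
\item If $k\geq1$ and $(k+1)(c+1)\geq n+4$, then every $kp^{n}$-ary map
$Mf\to R$ is homotopic, as a $k$-ary map, to an $\einfty$ map.
\end{enumerate}
\end{Theorem}

For example, a $K(2)$-local $\einfty$ ring spectrum has an $\einfty$
string orientation as soon as it has a $p$-ary one.  A given string
orientation of such a ring refines to an $\einfty$ map if and only if it
refines to a $p^{2}$-ary map.

\subsection{Optimality}

The arities in the first parts of these two theorems cannot be lowered, no
matter how highly connected $b$ is.

\begin{Theorem}\label{t-sharp}
Let $p$ be any prime and let $c\geq1$.  In each of the following cases
there are an $\einfty$ ring spectrum $R$ and a map $f\colon b\to bgl_{1}R$
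such that $Mf$ has an $m$-ary map to $R$, but no $\einfty$ $R$-algebra map
to $R$.
\begin{enumerate}
\item $n\geq1$, $m=p^{n}-1$, $R$ is $E(n)$-local, and $b$ is finite and
$c$-connective.
\item $n\geq2$, $m=p^{n-1}-1$, $R$ is $E(n)$-local and $p$-complete, and
$b$ is finite and $c$-connective.
\item $m=p$, $R$ is $K(1)$-local, and $b=H\Z/p$.
\end{enumerate}
\end{Theorem}

By (1), no finite arity works for all $\einfty$ ring spectra.  By (3), the
connectivity hypothesis cannot be deleted from Theorem~\ref{t-main}(1).
We have not determined the optimal arity when $pc<n+2$; our results place
it between $p^{n}$ and $(n+3)p^{n}$.  In particular, we do not know whether
$p^{n}$ is enough for all connected $b$ when $p<n+2$.

\subsection{The arity filtration of a spectrum}

Segal's machine rebuilds $b$ from its $\Gamma$-space.  Using only
$\Gamma_{m}$, it produces the $m$th term of a filtration
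\[
   \sinf\linf b=F_{1}b\to F_{2}b\to\dots\to b .
\]
We show in \S\ref{sec:thom} that $m$-ary maps $Mf\to R$ are null
homotopies of \eqref{eq:obs} on $F_{m}b$.  Behind Theorem~\ref{t-main} is
the following splitting, which needs no connectivity hypothesis.

\begin{Theorem}\label{t-split}
For every connective spectrum $b$, the map $\Lf F_{p^{n}}b\to\Lf b$ has a
section.  This is false with any smaller number in place of $p^{n}$.
\end{Theorem}

For $i\geq1$ the Bousfield--Kuhn functor splits $F_{1}b\to b$ after
$T(i)$-localization, but the splittings at different heights do not fit
together.  The main point, proved in \S\ref{sec:BK}, is that
$b/F_{m}b\to b/F_{pm}b$ is $T(i)$-locally null for all $m,i\geq1$.  We can
therefore remove the chromatic layers of the obstruction one at a time,
multiplying the arity by $p$ at each step.

\subsection{Historical remarks and related work}

The obstruction theory of \cite{ABGHR} extends that of May, Quinn, Ray,
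and Tornehave \cite{MQRT}.  Antol\'in-Camarena and Barthel \cite{ACB}
extended it further, to Picard spectra and to $E_{k}$ algebras.

The closest earlier result is due to Hopkins and Lawson \cite{HL}.  Using
the Arone--Lesh filtration \cite{AL}, they filter $MU$ by $\einfty$ Thom
spectra $MX_{m}$, and show that $MX_{p^{n}}\to MU$ is an $E(n)$-local
equivalence.  Their filtration is by the rank of a vector bundle, and
their proof depends on the acyclicity of its higher layers.  The arity
filtration exists for every Thom spectrum, but its higher layers need not
be acyclic, even rationally.  We do not compare the two filtrations, and
our theorems do not imply theirs.

At height one, Madsen, Snaith, and Tornehave \cite{MST} used transfers to
recognize infinite loop maps between spaces related to $K$-theory.  For
complex orientations at height at most two, see Balderrama
\cite{Balderrama} and Senger \cite{Senger}.  Burklund, Schlank, and Yuan
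\cite{BSY} proved that when $R$ is the Lubin--Tate spectrum of an
algebraically closed field, \eqref{eq:obs} is null as soon as
$R\wedge_{A}Mf$ is $K(n)$-locally nonzero.  For those rings arity one is
thus enough.  Theorem~\ref{t-sharp} shows how far the general case is from
this.

The filtration $F_{m}b$ and its layers are described by Kuhn
\cite{KuhnMcCord}, and arity restrictions of operads are studied by Barkan
\cite{Barkan}.  Proposition~\ref{t-discrepancy} is a telescopic form of a
theorem of Ando, Hopkins, and Rezk \cite[4.11]{AHR}.  The idea of studying
the Bousfield--Kuhn splitting through one universal class on $QS^{0}$ is
Rezk's \cite{Rezk}.  The lower bounds use the Conner--Floyd conjecture,
proved in \cite{RW,Mitchell}, and the comparison of partition complexes
with Tits buildings in \S\ref{sec:lower} is modeled on work of Arone and
Dwyer \cite{AD}.

\section{The arity filtration}\label{sec:filtration}

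In this section we recall the filtration and prove the two facts about it
which do not involve periodicity.  For a spectrum $y$, we write
$y_{\tors}$ for the fiber of $y\to H\Q\wedge y$.  It is rationally acyclic,
and it is $(e-1)$-connective if $y$ is $e$-connective.

\subsection{Definition and layers}

Let $G$ be a functor from $\Gamma$ to spectra with $G(*)=0$.  We define
$\partial_{m}G$ by requiring that $\Map(\partial_{m}G,Z)$ be the space of
natural transformations
\[
   G(T)\to T\wedge Z,\qquad T\in\Gamma_{m}.
\]
Thus $\partial_{0}G=0$ and $\partial_{1}G=G(S^{0})$.  Let $\sk_{m}G$ be the
left Kan extension of $G|_{\Gamma_{m}}$, prolonged to pointed simplicial
sets by geometric realization.  Then
\begin{equation}\label{eq:lin}
   \partial_{m}G\simeq\colim_{k}\Sigma^{-k}(\sk_{m}G)(S^{k}).
\end{equation}

For example, the category of factorizations of a given map of finite
pointed sets through objects of $\Gamma_{m}$ is contractible if the image
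lies in $\Gamma_{m}$, and is otherwise empty.  It follows that for a
nonempty finite set $I$,
\begin{equation}\label{eq:skeleton}
   \sk_{m}(T\mapsto T^{\wedge I})\simeq
   \bigl(T\mapsto\{\text{tuples in $T^{\wedge I}$ with at most $m$
   distinct entries}\}\bigr).
\end{equation}

In general $G(T)$ is a sum of cross effects indexed by the subsets of
$T\setminus\{*\}$, and $(\sk_{l}G)(T)$ is the sum over the subsets with at
most $l$ elements; compare \cite{Pirashvili}.  This leads to the standard
formula for the layers \cite{KuhnMcCord}: for $l\geq2$,
\begin{equation}\label{eq:layer}
   \partial_{l}G/\partial_{l-1}G\simeq
   (\Sigma K_{l}\wedge\cross_{l}G)_{h\Sigma_{l}}.
\end{equation}
Here $\cross_{l}G$ is the $l$th cross effect, and $K_{l}$ is the unreduced
suspension of the partition complex, a wedge of $(l-2)$-spheres.

\begin{Definition}
For a connective spectrum $b$, let
\[
   F_{m}b=\partial_{m}\bigl(T\mapsto\sinf\linf(T\wedge b)\bigr).
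\]
The counit $\epsilon\colon\sinf\linf(T\wedge b)\to T\wedge b$ classifies a
map $F_{m}b\to b$, whose cofiber we denote by $C_{m}b$.
\end{Definition}

By construction, a map $F_{m}b\to Z$ is a map between the restrictions to
$\Gamma_{m}$ of the $\Gamma$-spaces of $b$ and $Z$.  We have $C_{0}b=b$,
and $F_{\infty}b\simeq b$ by Segal's theorem \cite{Segal}.  The $l$th cross
effect is $\sinf(\linf b)^{\wedge l}$, so \eqref{eq:layer} gives the
following.

\begin{Lemma}\label{t-conn}
If $b$ is $c$-connective, then $C_{m}b$ is $((m+1)(c+1)-1)$-connective.
\qed
\end{Lemma}

\subsection{The rational case}

\begin{Lemma}\label{t-rational}
For every connective $b$ and every $k\geq0$, the map $C_{k}b\to C_{k+1}b$
factors through $(C_{k+1}b)_{\tors}$.
\end{Lemma}

\begin{proof}
We must show that the map is zero on rational homotopy groups.  The map
$F_{1}b\to b$ is surjective on homotopy groups, which settles the case
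$k=0$.  For $k\geq1$ it identifies $\pi_{*+1}C_{k}b$ with the kernel of
$\pi_{*}F_{k}b\to\pi_{*}b$.  So we must show that this kernel dies
rationally in $F_{k+1}b$.

Let $v$ be the rationalization of $\tau_{\geq1}b$.  The map
$\tau_{\geq1}b\to v$ extends over $b$, and the resulting map
$b\to H\pi_{0}b\times v$ induces a rational homology isomorphism on zeroth
spaces.  The rational homology of $\linf v$ is a free graded commutative
algebra.  Hence the augmented algebra $H\Q\wedge\sinf_{+}\linf b$ is the
tensor product of $\Q[\pi_{0}b]$ and a free algebra, and so it is
represented by a commutative differential graded algebra with zero
differential.  The functor $T\mapsto H\Q\wedge\sinf_{+}\linf(T\wedge b)$ is
given by the tensor powers of this algebra.  Its reduced part is therefore
a sum of suspensions of functors $G$ with values in $\Q$-vector spaces.

For such a $G$, the $l$th layer \eqref{eq:layer} is concentrated in degree
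$l-1$.  Thus $\partial_{k}G$ is $(k-1)$-truncated, and
$\partial_{k+1}G\to\partial_{\infty}G$ is an isomorphism on homotopy in
degrees at most $k-1$.  A class in $\pi_{*}\partial_{k}G$ which dies in
$\partial_{\infty}G$ therefore dies in $\partial_{k+1}G$.
\end{proof}

\subsection{The first step}

After localizing at $p$, the first map of the filtration raises
connectivity by more than Lemma~\ref{t-conn} suggests.

\begin{Lemma}\label{t-first}
If $b$ is $c$-connective with $c\geq1$, then $b\to(C_{1}b)_{(p)}$ factors
through a $pc$-connective, rationally acyclic spectrum.
\end{Lemma}

\begin{proof}
We localize everything at $p$.  Let $P_{r}$ be the $r$th stage of the
Goodwillie tower of $\sinf\linf$, evaluated at $b$.  Then $P_{1}=b$, and the
fiber of $F_{1}b\to P_{r}$ is $(r+1)c$-connective \cite{AK}.  The map
$P_{r}\to P_{r-1}$ is a pullback of
$(b^{\wedge r})^{h\Sigma_{r}}\to(b^{\wedge r})^{t\Sigma_{r}}$
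\cite{KuhnTate}.  The Tate construction vanishes for $r<p$, so
$P_{p-1}\to b$ has a section.  The same argument applied to the
rationalized functor shows that every $P_{r}\to P_{r-1}$ has a section
rationally.  Hence $F_{1}b\to P_{p-1}$ is surjective on rational homotopy.

Let $y$ be the cofiber of $F_{1}b\to P_{p-1}$; it is $(pc+1)$-connective.
The section gives a factorization $b\to P_{p-1}\to y\to C_{1}b$ of the
quotient map.  The middle map is rationally null, so it factors through
$y_{\tors}$.
\end{proof}

\section{Thom spectra and orientations of bounded arity}\label{sec:thom}

In this section we prove Theorems~\ref{t-main} and~\ref{t-complete}.  We
use the fact that, for $i,m\geq1$, the maps
\begin{equation}\label{eq:key}
   b\to L_{T(i)}C_{1}b\qquad\text{and}\qquad C_{m}b\to L_{T(i)}C_{pm}b
\end{equation}
are null.  This is proved in \S\ref{sec:BK}; see Theorem~\ref{t-key}.

\subsection{The universal property}

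\begin{Proposition}\label{t-universal}
Let $A\to R$ be a map of $\einfty$ ring spectra, and let
$f\colon b\to\pic A$ be a map of connective spectra.  Suppose that
$m\neq1$ or that $b$ is connected.  Then $\Map_{\leq m}(Mf,R)$ is
equivalent to the space of null homotopies of $F_{m}b\to b\to\pic R$,
compatibly with restriction in $m$.
\end{Proposition}

\begin{proof}
The case $m=0$ is trivial.  For $m=\infty$ this is the theorem of
\cite{ABGHR}, in the form given in \cite[\S3]{ACB}.

Let $\spaces$ be the category of spaces.  Give $\spaces_{/\Pic A}$ the
symmetric monoidal structure of \cite[2.2.2.4]{HA}, which agrees with Day
convolution \cite{Ramzi}.  The Thom spectrum functor from
$\spaces_{/\Pic A}$ to $A$-modules is symmetric monoidal and has a right
adjoint $U$ \cite{ABG}.  By \cite[7.3.2.7]{HA} the adjunction extends to an
adjunction relative to $\Gamma$.  It therefore induces an adjunction
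between the categories of sections over $\Gamma_{m}$.  Write $X=\linf b$.
By the definition of the monoidal structure on the slice, we find that
$\Map_{\leq m}(Mf,R)$ is the fiber over $\linf f$ of
\[
   \Map_{\leq m}(X,UR)\longrightarrow\Map_{\leq m}(X,\Pic A).
\]
These are spaces of $m$-ary maps of $\einfty$ spaces, and such maps are the
same as maps of $\Gamma$-spaces restricted to $\Gamma_{m}$.  Indeed the
comparison of \cite[2.4.1.7]{HA} only passes from a finite set to its
subsets, so it applies over $\Gamma_{m}$.

An $m$-ary map $X\to UR$ lands in the invertible components
$(UR)^{\times}$.  For $m\geq2$ this is because it is a homomorphism on
$\pi_{0}$, and for $m=1$ it is because $X$ is connected.  By the case
$m=\infty$ and the Yoneda lemma, $(UR)^{\times}$ is the zeroth space of the
fiber $y$ of $\pic A\to\pic R$, as an $\einfty$ space over $\Pic A$.  So
$\Map_{\leq m}(Mf,R)$ is the space of lifts of $F_{m}b\to\pic A$ to $y$.
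\end{proof}

\subsection{Units at finite height}

The spectrum of units of a local ring spectrum is not itself local, but
the failure is confined to low degrees.

\begin{Proposition}\label{t-discrepancy}
Let $t\geq n$, and let $R$ be a $p$-local $\einfty$ ring spectrum such that
the fiber of $R\to\Lf R$ is $t$-truncated.  For $q\geq0$ let
$Z_{q}=\tau_{\geq2}\Sigma^{-q}\pic R$.  Then $Z_{q}$ is $p$-local, it is
$p$-complete if $R$ is, and the fiber of $Z_{q}\to\Lf Z_{q}$ is
$(t+1)$-truncated.
\end{Proposition}

\begin{proof}
The nonzero homotopy groups of $Z_{q}$ are homotopy groups of $R$, which
gives the first two claims.  On bounded above spectra $\Lf$ is
rationalization.  Since $Z_{q}=\tau_{\geq2}\Sigma^{-q}Z_{0}$, it is
therefore enough to prove the last claim for $q=0$.  We have
$Z_{0}=\Sigma\, sl_{1}R$, where $sl_{1}R=\tau_{\geq1}gl_{1}R$.  Let $d$ be the
fiber of $sl_{1}R\to\Lf sl_{1}R$.  It is $p$-local and $\Lf$-acyclic, and we
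must show that it is $t$-truncated.

Let $Y$ be a $t$-connected pointed space such that $\sinf Y$ is
$\Lf$-acyclic.  The components of $0$ and $1$ in $\linf R$ are equivalent
as pointed spaces, so
\begin{equation}\label{eq:test}
   \Map(\sinf Y,d)\simeq\Map(\sinf Y,sl_{1}R)\simeq\Map(\sinf Y,R)\simeq *.
\end{equation}
The last equivalence uses the hypothesis on $R$.

By the periodicity theorem \cite{HS}, there are $p$-local finite spectra
$V_{0}=\Sph_{(p)}$, $V_{1},\dots,V_{n+1}$ such that $V_{i+1}$ is the cofiber
of a $v_{i}$ self map $w_{i}$ of $V_{i}$.  A high suspension of the dual of
$V_{n+1}$ has the form $\sinf Y$ with $Y$ as above.  By \eqref{eq:test},
$V_{n+1}\wedge d$ is bounded above.  Suppose that $V_{i+1}\wedge d$ is
bounded above, where $i\leq n$.  Then $w_{i}$ acts injectively on
$\pi_{*}(V_{i}\wedge d)$ in large degrees.  Since
$w_{i}^{-1}V_{i}\wedge d=0$, it follows that $V_{i}\wedge d$ is bounded
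above.  By descending induction, $d$ is bounded above.

Suppose that the top nonzero homotopy group of $d$ is $\pi_{j}d$, with
$j>t$.  It is a $p$-torsion group, so
\[
   [\sinf K(\Z/p,j),d]\cong\operatorname{Hom}(\Z/p,\pi_{j}d)\neq0.
\]
But $\sinf K(\Z/p,j)$ is $\Lf$-acyclic for $j>n$, by a theorem of Carmeli,
Schlank, and Yanovski \cite{CSY}.  This contradicts \eqref{eq:test}.
\end{proof}

\subsection{The obstruction theory}

\begin{Lemma}\label{t-chain}
Let $y_{0}\to y_{1}\to\dots\to y_{n}$ be maps of spectra such that
$y_{i-1}\to L_{T(i)}y_{i}$ is null for $1\leq i\leq n$.  Let $a\to y_{0}$ be
a map from a rationally acyclic spectrum.
\begin{enumerate}
\item The composite $a\to\Lf y_{n}$ is null.
\item If $a$ is $(t+2)$-connective and the fiber of $Z\to\Lf Z$ is
$(t+1)$-truncated, then every map $y_{n}\to Z$ is null on $a$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We show by induction that $a\to y_{i}$ factors through an
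$L_{i}^{f}$-acyclic spectrum $a_{i}$, starting with $a_{0}=a$.  By the
chromatic fracture square, the fiber of $L_{i}^{f}y_{i}\to L_{T(i)}y_{i}$ is
$L_{i-1}^{f}$-local.  Hence
\[
   [a_{i-1},L_{i}^{f}y_{i}]\cong[a_{i-1},L_{T(i)}y_{i}],
\]
and so $a_{i-1}\to y_{i-1}\to L_{i}^{f}y_{i}$ is null.  We can take $a_{i}$ to
be the fiber of $y_{i}\to L_{i}^{f}y_{i}$.  This proves (1).  In (2), the map
$a\to Z$ lifts by (1) to the fiber of $Z\to\Lf Z$, and the lift is null for
reasons of degree.
\end{proof}

By Lemma~\ref{t-rational}, the map $b\to C_{1}b$ factors through
$(C_{1}b)_{\tors}$.  By \eqref{eq:key} we can apply Lemma~\ref{t-chain}(1)
with $y_{i}=C_{p^{i}}b$, and we find that $b\to\Lf C_{p^{n}}b$ is null.  This
is the first assertion of Theorem~\ref{t-split}.

\begin{Proposition}\label{t-vanishing}
Let $t\geq0$, and let $Z$ be a $p$-local spectrum such that the fiber of
$Z\to\Lf Z$ is $(t+1)$-truncated.  Let $b$ be $c$-connective.  Then
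restriction
\[
   [C_{m}b,Z]\longrightarrow[C_{k}b,Z]
\]
is zero in each of the following cases.
\begin{enumerate}
\item[(a)] $k=0$, $m=p^{n}$, and $pc\geq t+2$.
\item[(b)] $k\geq0$, $m=(k+1)p^{n}$, and $(k+2)(c+1)\geq t+4$.
\item[(c)] $Z$ is $p$-complete, $n\geq1$, $k=0$, $m=p^{n-1}$, and
$c\geq t+3$.
\item[(d)] $Z$ is $p$-complete, $k\geq1$, $m=kp^{n}$, and
$(k+1)(c+1)\geq t+4$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Each case is an application of Lemma~\ref{t-chain}(2), whose hypothesis on
the $y_{i}$ holds by \eqref{eq:key}.

For (a), take $y_{i}=(C_{p^{i}}b)_{(p)}$, and let $a$ be the spectrum given
by Lemma~\ref{t-first}.  For (b), take $y_{i}=C_{(k+1)p^{i}}b$ and
$a=(y_{0})_{\tors}$.  This is $(t+2)$-connective by Lemma~\ref{t-conn}, and
$C_{k}b\to y_{0}$ factors through it by Lemma~\ref{t-rational}.

For (c), take $y_{0}=b$ and $y_{i}=C_{p^{i-1}}b$ for $i\geq1$.  For (d), take
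$y_{i}=C_{kp^{i}}b$.  In both cases $a=(y_{0})_{\tors}$ is
$(t+2)$-connective.  Moreover $[y_{0},Z]\cong[a,Z]$, because $Z$ is
$p$-complete and the cofiber of $a\to y_{0}$ is rational.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t-main} and~\ref{t-complete}]
The four parts of these theorems correspond to the four cases of
Proposition~\ref{t-vanishing} with $t=n$.  In each case $C_{m}b$ is
$2$-connective, and $k\geq2$ if $c=0$.  So Proposition~\ref{t-universal}
applies in arities $k$ and $m$.

An $m$-ary map $Mf\to R$ is thus an extension $u\colon C_{m}b\to\pic R$ of
$b\to\pic R$.  Its underlying $k$-ary map extends to an $\einfty$ map
exactly when $u$ is null on $C_{k}b$.  Since $C_{m}b$ is $2$-connective, $u$
lifts to the spectrum $Z_{0}$ of Proposition~\ref{t-discrepancy}.  By
Proposition~\ref{t-vanishing} it is null on $C_{k}b$.

A choice of $\einfty$ map identifies the restriction to arity $m$ with
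\[
   \Map(b,\Sigma^{-1}\pic R)\longrightarrow\Map(F_{m}b,\Sigma^{-1}\pic R).
\]
An element of the kernel on $\pi_{q}$ is the restriction to $b$ of a map
$C_{m}b\to\Sigma^{-q-1}\pic R$.  This map lifts to $Z_{q+1}$, so it is null
on $C_{k}b$, and hence on $b$.
\end{proof}

\begin{Remark}
The proof applies to any $p$-local $R$ for which the fiber of $R\to\Lf R$
is bounded above.  If this fiber is $t$-truncated with $t\geq n$, one
replaces $n$ by $t$ in the inequalities involving $c$.  The formulas for
the arities do not change.
\end{Remark}

\section{Lower bounds}\label{sec:lower}

In this section we prove Theorem~\ref{t-sharp} and the second assertion of
Theorem~\ref{t-split}.  The first two examples come from the polar part of
a total power operation in complex cobordism.

We treat these two examples together.  Let $(r,V)$ be either
$(n,\Sph_{(p)})$ with $n\geq1$, or $(n-1,\Sph/p)$ with $n\geq2$.  Let
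$\Delta=(\Z/p)^{r}$ and $m=p^{r}-1$.

\begin{Proposition}\label{t-example}
For every $c\geq1$ there are a $c$-connective finite spectrum $b$, an
$MU$-module $N$, and a map $b\to v_{n}^{-1}(N\wedge V)$ which is not null,
but which is null on $F_{m}b$.
\end{Proposition}

\subsection{The diagonal}

Let $\rho$ be the complex regular representation of $\Delta$, and let
$\bar\rho\subset\rho$ consist of the functions $\Delta\to\C$ with sum zero.
Let $\tS=S^{\infty\bar\rho}$.  It has pointed subspaces
\[
   \tS^{\mathrm{sing}}\subset\tS^{\mathrm{fat}}\subset\tS .
\]
The first consists of the points with nontrivial stabilizer.  The second
consists of the base point and those functions $\Delta\to\C^{\infty}$ in
$\infty\bar\rho$ which are not injective.  The quotients
\[
   J=\tS/\tS^{\mathrm{sing}},\qquad J'=\tS/\tS^{\mathrm{fat}}
\]
are free away from the base point.

If $N$ is a spectrum with $\Delta$-action and $Y$ is a pointed $\Delta$-CW
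complex, let $N[Y]$ be the colimit of $(Y_{\alpha}\wedge N)^{h\Delta}$ over
the finite subcomplexes $Y_{\alpha}\subset Y$.  Equivalently, it is the
genuine fixed point spectrum of $Y\wedge F(E\Delta_{+},N)$.  This
construction preserves homotopy colimits in $Y$, and
$N[Y]\simeq(Y\wedge N)_{h\Delta}$ when $Y$ is free.

\begin{Lemma}\label{t-diagonal}
There is a map $\delta_{b}\colon b\to b^{\wedge\Delta}[\tS]$, natural in the
connective spectrum $b$, such that the composite
\[
   F_{m}b\to b\to b^{\wedge\Delta}[\tS]\to b^{\wedge\Delta}[J']
\]
is null.  If $b=\sinf Y$, then $\delta_{b}$ is induced by the diagonal
$Y\to Y^{\wedge\Delta}$ and the inclusion $S^{0}\to\tS$.
\end{Lemma}

\begin{proof}
For any spectrum $y$, the diagonal of $\linf y$ gives a natural map
$\sinf\linf y\to(y^{\wedge\Delta})^{h\Delta}$.  Taking $y=T\wedge b$, we
obtain
\[
   \sinf\linf(T\wedge b)\longrightarrow b^{\wedge\Delta}[T^{\wedge\Delta}],
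\]
naturally in $T\in\Gamma$.  We apply $\partial_{m}$ and $\partial_{\infty}$.
The description \eqref{eq:skeleton} holds on every fixed set of
$T^{\wedge\Delta}$, and $(S^{2k})^{\wedge\Delta}=S^{2k}\wedge S^{k\bar\rho}$.
A function on $\Delta$ takes at most $m$ values exactly when it is not
injective.  So by \eqref{eq:lin} the target becomes
$b^{\wedge\Delta}[\tS^{\mathrm{fat}}]$ and $b^{\wedge\Delta}[\tS]$,
respectively.  This defines $\delta_{b}$, and shows that its restriction to
$F_{m}b$ factors through $b^{\wedge\Delta}[\tS^{\mathrm{fat}}]$.  For the last
claim, restrict along $\sinf Y\to F_{1}\sinf Y\to\sinf Y$, which is the
identity.
\end{proof}

\subsection{Poles and the toral class}

Give $MU$ the trivial action, and let $\Lambda=MU^{*}(B\Delta)$.  Write
$x_{\chi}\in\Lambda$ for the Euler class of a character $\chi$, and
$e=\prod_{\chi\neq1}x_{\chi}$ for the Euler class of $\bar\rho$.  We omit
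from the notation the even suspensions introduced by Thom isomorphisms.
Then $\pi_{*}MU[\tS]=\Lambda[e^{-1}]$, and the quotient maps induce
$\Lambda$-linear maps
\[
   \kappa\colon\Lambda[e^{-1}]\to\pi_{*}MU[J],\qquad
   \kappa'\colon\Lambda[e^{-1}]\to\pi_{*}MU[J'].
\]

Call a homotopy class of an $MU$-module $N$ \emph{essential} if its image
in $\pi_{*}v_{n}^{-1}(N\wedge V)$ is nonzero.  If an $MU$-module map takes a
class $x$ to an essential class, then $x$ is essential.

The Conner--Floyd conjecture \cite{RW,Mitchell} says that the toral class
\[
   \gamma_{n}=[(S^{1})^{n}\to B(\Z/p)^{n}]\in BP_{n}B(\Z/p)^{n}
\]
has annihilator $(p,v_{1},\dots,v_{n-1})$.  In particular no power of $v_{n}$
kills it.  It follows that $\gamma_{r}\in\pi_{r}(MU\wedge B\Delta_{+})$ is
essential.  This is immediate when $r=n$.  When $r=n-1$, the inclusion
$\Sigma\Sph/p\to\sinf B\Z/p$ of the $2$-skeleton carries the mod $p$
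reduction of $\gamma_{n-1}$ to $\gamma_{n}$.

\begin{Lemma}\label{t-pole}
The class $\kappa'(e^{-l})$ is essential for all sufficiently large $l$.
\end{Lemma}

\begin{proof}
Since $MU[-]$ is a homotopy orbit spectrum on free complexes, we may work
with $J$ and $J'$ up to equivariant maps which are underlying equivalences.

Let $\cP$ be the poset of partitions of the set $\Delta$, other than the
discrete and the indiscrete one.  For $\lambda\in\cP$, the functions
constant on the blocks of $\lambda$ form a subspace of $\infty\bar\rho$
whose unit sphere is contractible.  This family of spheres is closed under
nonempty intersections, and $\tS^{\mathrm{fat}}$ is the unreduced suspension
of its union.  The invariant partitions are the partitions into cosets of
subgroups, and the corresponding spheres give $\tS^{\mathrm{sing}}$ in the
same way.  As $\tS$ is contractible, this identifies $J\to J'$ with
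\begin{equation}\label{eq:posets}
   \Sigma|\cP^{\Delta}|^{\diamond}\longrightarrow\Sigma|\cP|^{\diamond},
\end{equation}
where $\diamond$ denotes unreduced suspension.

We first show that $\kappa(e^{-l})$ is essential for $l\geq1$.  Let
$\chi_{1},\dots,\chi_{r}$ be the coordinate characters, let
$\omega\subset\bar\rho$ be their sum, and let $J_{0}$ be the quotient of
$S^{\infty\omega}$ by its singular set.  Then
\[
   J_{0}=\bigwedge_{i}S^{\infty\chi_{i}}/S^{0}\simeq\Sigma^{r}E\Delta_{+}.
\]
The argument above identifies $J_{0}\to J$ with
$\Sigma|\cB|^{\diamond}\to\Sigma|\cP^{\Delta}|^{\diamond}$, where $\cB$ is the
poset of proper nontrivial coordinate subgroups.  For $r=1$ both posets are
empty.  For $r\geq2$, $|\cB|$ is an $(r-2)$-sphere inside the
$(r-2)$-dimensional complex $|\cP^{\Delta}|$.  Collapsing the complement of
an open top simplex of $|\cB|$ gives a left homotopy inverse to the
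inclusion, and $\Delta$ acts trivially on both complexes.  So in all cases
\[
   MU\wedge\Sigma^{r}B\Delta_{+}\simeq MU[J_{0}]\longrightarrow MU[J]
\]
is a split monomorphism of $MU$-modules.

The Thom class in $\pi_{2r}MU[S^{\omega}]$ maps to
$(x_{\chi_{1}}\cdots x_{\chi_{r}})^{-1}$ in $\pi_{*}MU[\tS]$.  We claim that
it maps to $\pm\gamma_{r}$ in $\pi_{*}MU[J_{0}]$.  For $r=1$, the cofiber
sequence $S^{0}\to S^{\chi}\to\Sigma S(\chi)_{+}$ and the evenness of
$\Lambda$ show that the Thom class maps to a generator of
$MU_{1}(S(\chi)/\Delta)\cong\Z$, and hence to $\pm\gamma_{1}$.  The general
case follows by taking external products.  Thus
$\kappa((x_{\chi_{1}}\cdots x_{\chi_{r}})^{-1})$ is essential.  It is a
$\Lambda$-multiple of $\kappa(e^{-l})$, so the latter is essential too.

Finally, the cofiber of \eqref{eq:posets} has finitely many cells, each
induced from a proper subgroup.  The map $S^{0}\to S^{\bar\rho}$ is null on
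restriction to every proper subgroup.  So for some $j$, the map
$S^{0}\to S^{j\bar\rho}$ becomes stably null when smashed with this cofiber.
Therefore $J\to S^{j\bar\rho}\wedge J$ extends stably over $J'$.  The
extension induces an $MU$-module map $MU[J']\to MU[J]$ which takes
$\kappa'(z)$ to $\kappa(e^{j}z)$.  Hence $\kappa'(e^{-l})$ is essential for
$l>j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{t-example}]
Choose $l$ as in Lemma~\ref{t-pole}, and then $k$ with $2(k-l)\geq c$.  Let
\[
   Y=(\C P^{p^{r}})^{\wedge k},\qquad b=\Sigma^{-2l}\sinf Y.
\]
Let $z_{1},\dots,z_{k}$ be the Euler classes of the tautological bundles.
Their product is a map $b\to\Sigma^{2(k-l)}MU$.  Using the $\einfty$
structure of $MU$ and the Thom isomorphism, it gives an equivariant map
$b^{\wedge\Delta}\to MU$.  Composing with $\delta_{b}$, we obtain
\[
   \psi\colon b\longrightarrow MU[\tS].
\]
By Lemma~\ref{t-diagonal}, the composite $F_{m}b\to MU[\tS]\to MU[J']$ is
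null.

We regard $\psi$ as an element of
$\Lambda[e^{-1}][z_{1},\dots,z_{k}]/(z_{1}^{p^{r}+1},\dots,z_{k}^{p^{r}+1})$,
and claim that
\begin{equation}\label{eq:psi}
   \psi=e^{-l}\prod_{i=1}^{k}g(z_{i}),\qquad
   g(z)=\prod_{\chi}(z+_{MU}x_{\chi}).
\end{equation}
By Lemma~\ref{t-diagonal}, the same construction for $\sinf Y$ gives the
total power operation of $z_{1}\cdots z_{k}$.  This operation is
multiplicative, and it takes the Euler class of a line bundle $L$ to the
Euler class of $\rho\otimes L$ \cite{Quillen}.  So for $\sinf Y$ we get
$\prod g(z_{i})$.  By naturality, $\delta_{\Sigma^{2l}b}$ is
$\Sigma^{2l}\delta_{b}$ followed by the map induced by the diagonal
$S^{2l}\to S^{l\rho}$.  Under the Thom isomorphism that map is
multiplication by $e^{l}$.  This proves \eqref{eq:psi}.

Modulo the augmentation ideal of $\Lambda$ we have $g(z)\equiv z^{p^{r}}$.
Since $\Lambda$ is complete with respect to this ideal, the coefficient of
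$z^{p^{r}}$ in $g(z)$ is a unit.  Hence the map $MU_{*}b\to\Lambda[e^{-1}]$
induced by $\psi$ takes the class dual to $(z_{1}\cdots z_{k})^{p^{r}}$ to
$e^{-l}$ times a unit of $\Lambda$.  By Lemma~\ref{t-pole}, the composite
$b\to v_{n}^{-1}(MU[J']\wedge V)$ is not null.
\end{proof}

\subsection{Proof of Theorem~\ref{t-sharp}}

Let $b\to W=v_{n}^{-1}(N\wedge V)$ be given by Proposition~\ref{t-example}.
The spectrum $W$ is a $v_{n}^{-1}MU_{(p)}$-module, so it is $E(n)$-local, and
in particular $\Lf$-local.  When $r=n$, this shows that
$\Lf F_{p^{n}-1}b\to\Lf b$ has no section.  That completes the proof of
Theorem~\ref{t-split}, the case $n=0$ being trivial.

\begin{proof}[Proof of parts (1) and (2)]
Let $R_{0}$ be the $E(n)$-local sphere when $r=n$.  When $r=n-1$ the
spectrum $W$ is $p$-complete, and we let $R_{0}$ be the $p$-completion of
the $E(n)$-local sphere.  Let $R=R_{0}\vee\Sigma^{-1}W$ be the trivial
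square-zero extension.

The functor which takes an $R_{0}$-module $I$ to the fiber of
$gl_{1}(R_{0}\vee I)\to gl_{1}R_{0}$ preserves products, and its zeroth space
is naturally $\linf I$.  A product-preserving functor from an additive
category to spaces lifts uniquely to connective spectra, so this fiber is
$\tau_{\geq0}I$.  Thus $\tau_{\geq1}W$ is a summand of $bgl_{1}R$.  As $b$ and
$F_{m}b$ are connected, we obtain a map $f\colon b\to bgl_{1}R$ which is not
null but is null on $F_{m}b$.  Now apply Proposition~\ref{t-universal}.
\end{proof}

\begin{proof}[Proof of part (3)]
Let $R=F(S^{1}_{+},KU_{p})$.  Then $\tau_{\geq1}gl_{1}KU_{p}$ is a summand of
$bgl_{1}R$.  Its bottom homotopy group is split off by line bundles, and the
complement is equivalent to $Z=\tau_{\geq4}KU_{p}$ by the theorem of Adams
and Priddy \cite{AP}.  So it is enough to find a map $H\Z/p\to Z$ which is
not null, but is null on $F_{p}(H\Z/p)$.

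Since $H\Z$ is $K(1)$-acyclic,
\[
   [\Sigma H\Z,Z]\cong[\Sigma^{2}H\Z,\tau_{\leq2}KU_{p}]\cong\Z_{p}.
\]
Let $h\colon\Sigma H\Z\to Z$ correspond to $1$, and let
$\beta\colon H\Z/p\to\Sigma H\Z$ be the Bockstein.  Then $h\beta\neq0$,
because $h$ is not divisible by $p$.

The map of pointed spaces $\linf\beta\colon\Z/p\to S^{1}$ is null.  So
$\beta$ induces the null map on the $p$th layers \eqref{eq:layer}, and
$F_{p}\beta$ lifts to $F_{p-1}(\Sigma H\Z)$.  For $l<p$, the $l$th layer for
$\Sigma H\Z$ is $p$-locally a wedge of $(2l-1)$-spheres.  Since $Z$ is
$p$-local with even homotopy, every map $F_{p-1}(\Sigma H\Z)\to Z$ is null.
Hence $h\beta$ is null on $F_{p}(H\Z/p)$.
\end{proof}

\section{Infinite loop maps after Bousfield--Kuhn}\label{sec:BK}

In this section we prove the result \eqref{eq:key} on which
\S\ref{sec:thom} depends.  Fix $i\geq1$, and write $L=L_{T(i)}$.

\begin{Theorem}\label{t-key}
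For every connective spectrum $b$ and every $m\geq1$, the maps
$b\to LC_{1}b$ and $C_{m}b\to LC_{pm}b$ are null.
\end{Theorem}

\subsection{The Bousfield--Kuhn section}

The Bousfield--Kuhn functor $\Phi$ takes pointed spaces to $T(i)$-local
spectra.  It inverts the inclusion of the component of the base point, and
there is a natural equivalence $\Phi\linf\simeq L$
\cite{Bousfield,KuhnGuide}.  Applying $\Phi$ to the unit
$\linf b\to\linf\sinf\linf b$ gives a natural map
\[
   s\colon b\longrightarrow Lb\longrightarrow L\sinf\linf b=LF_{1}b .
\]
By the triangle identity, $L\epsilon\circ s$ is the localization map of $b$.
Moreover $s$ factors through $L\sinf\linf_{0}b$, where $\linf_{0}b$ is the
component of the base point.

It follows that $LF_{j}b\to Lb$ has a section for every $j\geq1$.  In
particular $b\to LC_{1}b$ is null.

\subsection{The universal example}

\begin{Lemma}\label{t-sphere}
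Let $Z$ be a $p$-local spectrum and $u\colon F_{p}\Sph\to Z$ a map.  Let
$u_{1}\colon QS^{0}\to\linf Z$ be its underlying map of pointed spaces, and
let $z=u_{1}(1)\in\pi_{0}Z$.  Then $u_{1}$ and $\linf z$ are homotopic on the
component $Q_{0}S^{0}$.
\end{Lemma}

\begin{proof}
After subtracting $F_{p}\Sph\to\Sph\xrightarrow{z}Z$ from $u$, we may assume
that $z=0$.  The map $u_{1}$ defines a natural operation
$\pi^{0}(B)\to Z^{0}(B)$ on the stable cohomotopy of a space $B$.  It is
additive, because $u$ commutes with the fold map in $\Gamma_{2}$.  It also
commutes with the transfer along a $p$-fold covering $\widetilde B\to B$.
Indeed, for an infinite loop space $X$, the transfer of a map
$\widetilde B\to X$ is the composite
\[
   B\to(\widetilde B^{p})_{h\Sigma_{p}}\to(X^{p})_{h\Sigma_{p}}\to X,
\]
and the last map is induced by the $\Sigma_{p}$-invariant fold map in
$\Gamma_{p}$.

Let $j_{q}\in\pi^{0}(B\Sigma_{q})$ be the class of the standard
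$\Sigma_{q}$-set with $q$ elements, and let $G\subset\Sigma_{q}$ be a Sylow
$p$-subgroup.  The restriction of $j_{q}$ to $BG$ is a sum of transfers of
$1$ from subgroups of $G$.  Each of these transfers is a composite of
transfers of index $p$.  Since $u_{1}(1)=0$, the class $u_{1}(j_{q})$
vanishes on $BG$.  As $Z$ is $p$-local, it vanishes on $B\Sigma_{q}$.  By
additivity, $u_{1}(j_{q}-q)=0$.

By the Barratt--Priddy--Quillen theorem, the classes $j_{q}-q$ assemble to a
homology equivalence $B\Sigma_{\infty}\to Q_{0}S^{0}$.  The maps
$B\Sigma_{q}\to B\Sigma_{q+1}$ are stably split injective, by the transfer
argument of \cite{Dold,KP}.  So the $\lim^{1}$ term vanishes, and
$Z^{0}(Q_{0}S^{0})\cong\lim_{q}Z^{0}(B\Sigma_{q})$.  Hence $u_{1}$ is null on
$Q_{0}S^{0}$.
\end{proof}

\begin{Proposition}\label{t-natural}
The natural transformation $\iota\colon F_{1}b\to LF_{p}b$, of functors of
the connective spectrum $b$, factors as
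\[
   F_{1}b\xrightarrow{\ \epsilon\ }b\xrightarrow{\ \sigma\ }LF_{p}b
\]
for a natural transformation $\sigma$.
\end{Proposition}

\begin{proof}
Let $\sigma=L\iota\circ s$.  The functor $F_{1}=\sinf\Map(\Sph,-)$ is
corepresented.  By the Yoneda lemma, a natural transformation from $F_{1}$
to a functor $G$ with $G(0)=0$ is determined up to natural homotopy by its
value on the class $[1]\in\pi_{0}\sinf QS^{0}$.

For $\iota$ this value is $z=\iota[1]\in\pi_{0}LF_{p}\Sph$.  For
$\sigma\epsilon$ it is $L\iota(s(1))$.  The class $s(1)$ comes from
$L\sinf Q_{0}S^{0}$.  By Lemma~\ref{t-sphere} with $Z=LF_{p}\Sph$, the maps
$\iota$ and $z\circ\epsilon$ agree on $\sinf Q_{0}S^{0}$.  Since
$L\epsilon(s(1))=1$, we conclude that $L\iota(s(1))=z$.
\end{proof}

\subsection{Proof of Theorem~\ref{t-key}}

Consider the universal natural transformation
\[
   w_{U}\colon\sinf\linf(U\wedge b)\longrightarrow U\wedge F_{pm}b,
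   \qquad U\in\Gamma_{pm}.
\]
Restrict it along the smash product
$\Gamma_{p}\times\Gamma_{m}\to\Gamma_{pm}$, and use the universal property of
$\partial_{p}$ in the first variable.  The result is a natural
transformation
\[
   \mu_{T}\colon F_{p}(T\wedge b)\longrightarrow T\wedge F_{pm}b,
   \qquad T\in\Gamma_{m},
\]
whose restriction to $F_{1}(T\wedge b)$ is $w_{T}$.  By
Proposition~\ref{t-natural}, the composite of $w_{T}$ with localization
factors, naturally in $T\in\Gamma_{m}$, as
\[
   \sinf\linf(T\wedge b)\xrightarrow{\ \epsilon\ }T\wedge b
   \xrightarrow{\ L\mu_{T}\circ\sigma\ }T\wedge LF_{pm}b .
\]
Since $T=\Map_{*}(S^{0},T)$, the Yoneda lemma shows that the second
transformation has the form $T\wedge\tau$ for a single map
$\tau\colon b\to LF_{pm}b$.  Now $w|_{\Gamma_{m}}$ classifies
$F_{m}b\to F_{pm}b$, and $\epsilon$ classifies $F_{m}b\to b$.  We have
therefore shown that $F_{m}b\to LF_{pm}b$ factors through $F_{m}b\to b$.

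It follows that the composite
\[
   \Sigma^{-1}C_{m}b\longrightarrow\Sigma^{-1}LC_{pm}b
   \longrightarrow LF_{pm}b
\]
is null.  The second map is a split monomorphism, because $LF_{pm}b\to Lb$
has a section.  So the first map is null.  \qed

\end{document}
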